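\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,algorithm,framed,geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}

\newcommand{\eps}{\epsilon}
\newcommand{\cut}{\mathtt{cut}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\Lap}{\operatorname{Lap}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\PPP}{\mathcal{P}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\NNN}{\mathcal{N}}

\title{On Differentially Private Cut Sparsification\\ without Additive Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an efficient edge-differentially private algorithm that preserves every cut of an $n$-vertex graph up to a factor of $1\pm\gamma$, with no additive error, whenever the minimum cut is at least $\mathrm{polylog}(n)/(\gamma^3\eps)$. The best previous guarantees have nearly linear additive error, and so become multiplicative only at nearly linear connectivity. On an arbitrary multigraph, we output a true cut sparsifier of the input minus some edges of polylogarithmic strength. Our threshold is tight up to polylogarithmic factors: for constant $\gamma$ and polynomially small $\delta$, connectivity $\Omega(\log(n)/\eps)$ is necessary.
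\end{abstract}

\section{Introduction}

Consider a graph whose vertices are public and whose edges are sensitive records (calls between subscribers, payments between accounts, contacts between patients). The bottlenecks and flow capacities of such a graph are determined by its cuts. A \emph{cut sparsifier} \cite{BK} is a sparse weighted graph $H$ that can stand in for the input $G$, because
\begin{equation}\label{eq:goal}
(1-\gamma)\,\cut_G(S)\;\le\;\cut_H(S)\;\le\;(1+\gamma)\,\cut_G(S)\qquad\text{for every set of vertices } S.
\end{equation}
\begin{framed}
\centering\emph{On which graphs can a differentially private (DP) algorithm achieve \eqref{eq:goal}?}
\end{framed}
It cannot do so on all graphs, since \eqref{eq:goal} distinguishes a cut with one edge from an empty cut. Research on private cut release, starting with \cite{GRU,BBDS}, has therefore allowed an additive error. This error was recently reduced to $\tilde O(n)$ in polynomial time \cite{EKK}, which is nearly optimal in the worst case \cite{DMN}.

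An error of this size, however, erases the cuts that one usually looks for. Take two $k$-edge-connected graphs on $n/2$ vertices each, and join them by $k$ edges. Unless $k$ is nearly linear in $n$, the guarantee says nothing about the bottleneck between the two halves. An additive error proportional to the smaller side of the cut would not help either. On the other hand, the impossibility above relies on cuts with very few edges. This leaves open whether such cuts are the only obstruction to \eqref{eq:goal}. We prove that they are.

\subsection*{Problem Descriptions}
The vertex set $V$ is public and has size $n\ge2$. A \emph{weighted graph} is a nonnegative vector indexed by pairs of vertices, and a \emph{multigraph} is such a vector with integer entries. Two graphs are neighbors if their $\ell_1$ distance is at most $1$, so neighboring multigraphs differ in one edge. We write $\cut_G(S)$ for the weight of the edges with exactly one endpoint in $S$.

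A graph is \emph{$k$-edge-connected} if all its nontrivial cuts have weight at least $k$; a single vertex qualifies. The \emph{$k$-strong components} of $G$ are the maximal vertex sets that induce $k$-edge-connected subgraphs. They partition $V$, and an edge joining two of them is called \emph{$k$-weak} \cite{BK}.

\medskip\noindent
\begin{minipage}[t]{0.48\textwidth}
\begin{framed}
\begin{center}\underline{\textbf{Well-connected graphs}}\end{center}
\underline{\textbf{Input:}} a $k$-edge-connected graph $G$.

\smallskip
\underline{\textbf{Output:}} a graph $H$ satisfying \eqref{eq:goal}.
\end{framed}
\end{minipage}\hfill
\begin{minipage}[t]{0.48\textwidth}
\begin{framed}
\begin{center}\underline{\textbf{Arbitrary graphs}}\end{center}
\underline{\textbf{Input:}} a multigraph $G$.

\smallskip
\underline{\textbf{Output:}} a sparsifier of $G-B$, where $B$ contains only $k$-weak edges.
\end{framed}
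\end{minipage}

\medskip\noindent
In both tasks privacy must hold on all inputs, and the goal is to make $k$ small. We only discuss accuracy, because the output can be reduced to $O(n/\gamma^2)$ edges by post-processing \cite{BSS}.

Throughout, $\eps,\delta,\beta,\gamma\in(0,1/2]$, where $\beta$ is the failure probability, and $\ell=\ln\frac{n}{\gamma\delta\beta}$. An algorithm is \emph{efficient} if its running time is polynomial in $n$, the total weight, $1/\gamma$, $1/\eps$ and $\ell$. We assume real arithmetic and exact Laplace and Gaussian samples.

\section{Overview of Main Results}

\subsection{Strong Components (Section~\ref{sec:strong})}
Our first result locates the well-connected pieces of a graph. For any $k\ge 2(1+\ln(2/\delta))/\eps$, Theorem~\ref{thm:strong} privately partitions $V$ into parts that induce $k$-edge-connected subgraphs, without splitting any $K$-strong component, where
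\begin{equation}
K=O\bigl(k\log(n/\beta)\bigr).
\end{equation}

\subsubsection*{Highlight: Peeling until a Span Repeats (Algorithm~\ref{alg:strong})}
Our guarantee is modeled on that of the peeling technique of Kaplan, Mansour, Moran, Stemmer and Tur \cite{KMMST}. They repeatedly remove a greedy maximal independent set from a sequence of vectors. The spans of the removed sets form a descending chain with few distinct members, and the multiplicity of each member is stable. The first span that repeats many times can therefore be released, at the price of the sets that were peeled before it.

In a graph the independent sets are forests and the spans are vertex partitions; the peeling is then the forest decomposition of \cite{NI}. Applied directly, the method may discard about $(n/\eps)\log(n/\delta)$ forests, which can be the whole of a simple graph. The reason is that every repetition costs a forest, and the chain has $n$ levels.

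Our algorithm also builds a descending chain and stops at the first partition that repeats many times. However, we choose the next partition at random, and we peel only the edges that cross it. Repetitions then cost no edges, and a repetition certifies high connectivity. Privacy follows because each edge is peeled at most once, by an argument that Gupta et al.\ \cite{GLMRT} introduced for set cover. Everything we discard lies in the first $O(K\log n)$ forests of the greedy peeling (Proposition~\ref{prop:weak}).

\subsection{Cut Sparsifiers (Section~\ref{sec:cuts})}
Theorem~\ref{thm:connected} achieves \eqref{eq:goal} efficiently on every graph whose minimum cut is at least
\begin{equation}\label{eq:Lambda}
\Lambda=O\Bigl(\frac{\ell^{23}}{\gamma^3\eps}\Bigr).
\end{equation}
More generally, call two vertices equivalent if no cut of weight less than $\Lambda$ separates them, and let $c$ be the number of equivalence classes. Then the additive error is at most $\gamma\Lambda(c-1)$.

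Theorem~\ref{thm:all} combines this with Theorem~\ref{thm:strong} to solve the second task. Its output approximates $G-B$ multiplicatively and overestimates no cut of $G$, where $B$ contains only $O(\Lambda\ell)$-weak edges. Thus, while \cite{KMMST} preserve the span of the input minus its first few layers, for graphs we preserve all of its cuts. Theorem~\ref{thm:lower} gives lower bounds for both tasks.

Previous work has focused on the worst-case additive error. Without multiplicative error, it is $\tilde\Theta(n^{3/2})$ \cite{GRU,EKKL}. With multiplicative error, $\tilde O(n)$ is achievable in exponential time \cite{BBDS,EKKL}. In polynomial time, Aamand et al.\ \cite{ACD} obtained $n^{5/4+o(1)}$, Fan et al.\ \cite{FLPXZ} obtained $n^{13/12+o(1)}$, and Eli\'a\v{s} et al.\ \cite{EKK} obtained $\tilde O(n)$. Liu and Meng \cite{LM} then addressed the remaining logarithmic gap. These bounds yield \eqref{eq:goal} only when the minimum cut is at least linear in $n$.

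The plan of splitting the graph into well-connected pieces appears in \cite{ACD,FLPXZ}. Their pieces are expanders, where large sets have large cuts that absorb the noise. Our pieces may have balanced cuts of polylogarithmic weight. To our knowledge, no earlier algorithm achieves \eqref{eq:goal} under a polylogarithmic bound on the minimum cut alone. We do not improve the worst-case bounds: when $c=\Theta(n)$, our logarithmic factors are larger than those of \cite{EKK}.

\subsubsection*{Highlight: Paying per Cluster instead of per Vertex (Algorithm~\ref{alg:refine})}
In Appendix~\ref{app:adj} we privately approximate a quadratic form, with an additive error that is polylogarithmic per nonzero coordinate of the test vector. In vertex coordinates, the vector representing a sparse cut may have $n/2$ nonzero coordinates. We therefore use the clusters of a R\"acke tree \cite{Racke} as coordinates. There, an edge has $O(\log n)$ nonzero coordinates. Moreover, if the minimum cut is at least $\Lambda$, then a cut of weight $x$ has only $\tilde O(x/\Lambda)$ nonzero coordinates. The additive error thus becomes multiplicative.

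The tree depends on the private graph. We break this circularity by starting from a crude public overestimate, and improving it $O(\log n)$ times. Such chains of approximations were used for non-private sparsification in \cite{LMP,KLMMS}, and trees were used as preconditioners for flows in \cite{Sherman}.

\subsection{Optimization}
Consider any problem that minimizes a nonnegative combination of cut values over a public set of solutions. Examples include minimum $s$--$t$ cut, multiway cut, minimum bisection and sparsest cut. Running a non-private approximation algorithm on our output gives a DP algorithm that, on $\Lambda$-edge-connected graphs, has the same ratio up to a factor of $1+O(\gamma)$ and no additive loss. On general graphs, even minimum $s$--$t$ cut requires additive error $\Omega(n)$ \cite{DMN}.

\subsection{Open Questions}
The exponent in \eqref{eq:Lambda} is not optimized. It would be interesting to know whether connectivity $O(\log(n)/\eps)$ suffices for constant $\gamma$, and whether Theorem~\ref{thm:connected} holds with $\delta=0$. One may also ask which other matroids admit an efficient analogue of Theorem~\ref{thm:all}.

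\section{Strong Components}\label{sec:strong}

\subsection{Weak Edges and Peeled Forests}
A \emph{peeling} of a multigraph is a sequence $F_1,F_2,\dots$ in which $F_t$ is a maximal forest among the edges outside $F_1\cup\dots\cup F_{t-1}$. The stable partition of \cite{KMMST} is one example. The following proposition is essentially due to Bencz\'ur and Karger \cite{BK}.

\begin{prop}\label{prop:weak}
Let $K$ be a positive integer, and let $G$ be a multigraph with $b$ many $K$-strong components. Then $G$ has at most $K(b-1)$ edges that are $K$-weak. In every peeling, they all lie in the first $2K\lceil\log_2n\rceil$ forests.
\end{prop}
\begin{proof}
Contract the strong components and delete loops. The resulting graph $G^\circ$ consists of the weak edges. It has no $K$-edge-connected subgraph on two or more vertices, since the union of the corresponding components would be $K$-edge-connected. So every subgraph on $r\ge2$ vertices has a cut with fewer than $K$ edges, and by induction it has at most $K(r-1)$ edges. This proves the first claim. Applied to each connected component, it also shows that a set of weak edges of rank $r$ in $G^\circ$ has size at most $Kr$. Here the rank is the size of a spanning forest.

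Let $B_t$ be the set of weak edges outside $F_1\cup\dots\cup F_{t-1}$, and let $r_t$ be its rank in $G^\circ$. The endpoints of each edge of $B_t$ are connected in $F_t$. Hence $F_t\cap B_t$ spans $B_t$ in $G^\circ$, and $|F_t\cap B_t|\ge r_t$. Since $r_t$ is nonincreasing, summing over $2K$ consecutive forests gives $2Kr_{t+2K}\le|B_t|\le Kr_t$. So the rank, which is initially less than $n$, halves every $2K$ forests.
\end{proof}

\subsection{Private Strong Components}
For a multigraph $G$ and $k\ge1$, the \emph{Ising distribution} $\mu_G$ gives each coloring $\sigma:V\to\{0,1\}$ probability proportional to $\exp(-\cut_G(\sigma^{-1}(1))/k)$. We use the following known results.

\begin{fact}\label{fact:ising}
\begin{enumerate}
\item \cite{JS,RW,GJ} One can sample from $\mu_G$, up to total variation distance $\xi$, in time polynomial in the size of $G$ and $\log(1/\xi)$.\footnote{Parallel edges reduce to the case of simple graphs by subdividing every edge and adjusting the temperature.}
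\item \cite{Griffiths} For any $u,v$, adding edges to $G$ does not increase $\Pr_{\sigma\sim\mu_G}[\sigma(u)\ne\sigma(v)]$.
\item \cite{KS} For every integer $j\ge1$, a $K$-edge-connected graph on at most $n$ vertices has at most $n^{2j}$ cuts of weight at most $jK$.
\end{enumerate}
\end{fact}

To handle approximate sampling, we note that an algorithm that is within total variation distance $\xi$ of an $(\eps,\delta)$-DP algorithm on every input is $(\eps,\delta+4\xi)$-DP. For a partition $\PPP$ of $V$, let $G_\PPP$ consist of the edges of $G$ that lie inside a part.

\begin{algorithm}[H]
\caption{Private Strong Components}\label{alg:strong}
\textbf{Input:} A multigraph $G$ and a parameter $k\ge2(1+\ln(2/\delta))/\eps$.
\begin{enumerate}
\item Set $\PPP=\{V\}$ and $s=\lceil4\ln(4n/\beta)\rceil$.
\item Repeat the following round until $\PPP$ has stayed unchanged for $s$ consecutive rounds: sample $\sigma\sim\mu_{G_\PPP}$, and split each part of $\PPP$ into its nonempty color classes.
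\item \textbf{Output} $\PPP$.
\end{enumerate}
\end{algorithm}

\begin{theorem}[Private Strong Components]\label{thm:strong}
Algorithm~\ref{alg:strong} is efficient and $(\eps,\delta)$-DP. Let $K=\lceil k\ln(8n^6s/\beta)\rceil$. With probability at least $1-\beta$:
\begin{enumerate}
\item Every part of $\PPP$ induces a $k$-edge-connected subgraph.
\item Every $K$-strong component of $G$ is contained in a part of $\PPP$.
\end{enumerate}
\end{theorem}
\begin{proof}
The partitions form a chain with at most $n$ distinct members, so there are at most $ns$ rounds. We sample with error $\min(\beta,\delta)/(8ns)$ in each round. It then suffices to prove that, with exact sampling, the algorithm is $(\eps,\delta/2)$-DP and fails with probability at most $\beta/2$.

We start with privacy, and treat the whole sequence $\pi$ of colorings as the output. Let $G'$ be $G$ plus an edge $\{u,v\}$. Call a round \emph{live} if $u$ and $v$ share a part when it begins. In all other rounds, the two inputs give the same distribution.

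In a live round $t$, let $q_t$ be the probability under $G'$, given the past, that $\sigma(u)\neq\sigma(v)$. The normalizing constants under $G$ and $G'$ satisfy $Z=Z'(1+(e^{1/k}-1)q_t)$. The ratio of the probabilities of $\sigma$ under $G'$ and under $G$ is therefore
\[
e^{-1[\sigma(u)\ne\sigma(v)]/k}\,\bigl(1+(e^{1/k}-1)q_t\bigr).
\]
At most one live round has $\sigma(u)\ne\sigma(v)$, and $e^{1/k}-1\le2/k$. Setting $q_t=0$ in the other rounds, we get
\begin{equation}\label{eq:ratio}
e^{-1/k}\;\le\;\frac{\Pr_{G'}[\pi]}{\Pr_G[\pi]}\;\le\;\exp\Bigl(\frac2k\sum_tq_t\Bigr).
\end{equation}
The lower bound is at least $e^{-\eps}$. For the upper bound, define
\[
M_t=1[u,v\text{ share a part after round }t]\cdot\exp(q_1+\dots+q_t).
\]
Since $(1-q)e^q\le1$, this is a nonnegative supermartingale under $G'$, with $M_0=1$. If $\sum_tq_t>1+\ln(2/\delta)$, then $M_t>2/\delta$ just before the last live round. By the maximal inequality, this has probability at most $\delta/2$. Otherwise, the upper bound in \eqref{eq:ratio} is at most $e^\eps$. This proves privacy.

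For Item 1, suppose that some part $C$ has a cut with fewer than $k$ edges in $G[C]$. Different parts are colored independently. The two constant colorings of $C$ have weight $1$ each, and the two colorings defined by this cut have weight at least $1/e$ each. So $C$ is split with probability at least $1/(1+e)>1/4$ in each round. Hence, the probability of stopping at a partition that violates Item 1 is at most $n(3/4)^s\le\beta/4$.

For Item 2, let $Q$ be a $K$-strong component that lies inside a part at the start of a round, and let $u,v\in Q$. Then $G_\PPP$ contains $G[Q]$. By Items 2 and 3 of Fact~\ref{fact:ising},
\[
\Pr[\sigma(u)\ne\sigma(v)]\;\le\sum_{\text{nontrivial cuts $S$ of }G[Q]}e^{-\cut_{G[Q]}(S)/k}\;\le\;\sum_{j\ge1}n^{2(j+1)}e^{-jK/k}\;\le\;2n^4e^{-K/k}.
\]
Pair each vertex with a fixed representative of its strong component. A union bound over these pairs and over the rounds bounds the failure probability by $2n^6se^{-K/k}\le\beta/4$.
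\end{proof}

\section{Cut Sparsifiers}\label{sec:cuts}

For a weighted graph $g$, let $A_g$ be its adjacency matrix and $D_g$ its diagonal matrix of degrees. We write $\pm M\preceq M'$ for $-M'\preceq M\preceq M'$. The following lemma is proved in Appendix~\ref{app:adj}.

\begin{lem}\label{lem:adj}
For public $m>0$ and $\alpha\in(0,1/2]$, there is an $(\eps,\delta)$-DP algorithm, efficient in the sense above with $\alpha$ in place of $\gamma$, with the following property. Given a weighted graph $g$ on $n$ vertices with $\|g\|_1\le m$, with probability at least $1-\beta$ it outputs a weighted graph $h$ such that
\[
\pm(A_h-A_g)\preceq\alpha D_g+\lambda I,\qquad\text{where }\ \lambda=O\Bigl(\frac{1}{\alpha^2\eps}\ln^6\frac{n(2+\eps m)}{\alpha\delta\beta}\Bigr).
\]
\end{lem}

We also need R\"acke's hierarchical decomposition. We state it for cuts, which is a consequence of the original statement for flows (see, e.g., \cite{ADK}).

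\begin{fact}[\cite{Racke,BKR,HHR}]\label{fact:tree}
Let $W$ be a connected weighted graph on $V$ whose nonzero weights are within a factor $\mathrm{poly}(n)$ of each other. One can find in polynomial time a laminar family $\TTT$, containing $V$ and all singletons, with the following properties, where $p=O(\log n)$ and $q=O(\log^4n)$.
\begin{enumerate}
\item Each vertex lies in at most $p/2$ sets of $\TTT$.
\item For every $S\subseteq V$ there is a labeling $z:\TTT\to\{0,1\}$ with $z(\{v\})=1[v\in S]$ for all $v$, such that
\[
\sum_{C\in\TTT\setminus\{V\}}\cut_W(C)\,\bigl|z(C)-z(\mathrm{parent}(C))\bigr|\;\le\;q\cdot\cut_W(S).
\]
\end{enumerate}
\end{fact}

\subsection{Refining a Public Overestimate}
Given $\TTT$, let $\TTT'=\TTT\setminus\{V\}$, so that $|\TTT'|\le2n$. For each pair $e=\{u,v\}$, in an arbitrary fixed order, define $a_e\in\{0,\pm1\}^{\TTT'}$ by $a_e(C)=1[u\in C]-1[v\in C]$. This vector has at most $p$ nonzero entries. For a weighted graph $g$ on $V$, let
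\[
M(g)=\sum_eg(e)\,a_ea_e^{T}.
\]
Define two weighted graphs on the vertex set $\TTT'$ by $g^\pm(\{C,C'\})=\sum_eg(e)\max\{\pm a_e(C)a_e(C'),0\}$. Then
\begin{equation}\label{eq:split}
M(g)=\Diag(\cut_g(C))+A_{g^+}-A_{g^-}\qquad\text{and}\qquad D_{g^+}+D_{g^-}\preceq p\cdot\Diag(\cut_g(C)).
\end{equation}

\begin{algorithm}[H]
\caption{\texttt{Refine}}\label{alg:refine}
\textbf{Input:} A private graph $g$ with weights in $[0,3\Lambda]$, a public graph $W$ as in Fact~\ref{fact:tree}, and $\zeta\in(0,1/4]$.
\begin{enumerate}
\item Compute $\TTT$ from $W$, and set $\Gamma=\Diag(\cut_W(C))_{C\in\TTT'}$.
\item Apply Lemma~\ref{lem:adj} to each of $g^+/p^2$ and $g^-/p^2$, with $\alpha=\zeta/(6pq)$, $m=3\Lambda n^2$ and parameters $(\eps/3,\delta/2,\beta/3)$. Let $h^+$ and $h^-$ be the results.
\item Set $\hat M=\Diag\bigl(\cut_g(C)+\Lap(3p/\eps)\bigr)+p^2(A_{h^+}-A_{h^-})$.
\item Over graphs $h$ with weights in $[0,3\Lambda]$, minimize $t$ subject to $\pm(M(h)-\hat M)\preceq t\,\Gamma$. Solve this semidefinite program up to additive error $\zeta/(3q)$, and \textbf{output} $h$.
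\end{enumerate}
\end{algorithm}

Let $\lambda$ be the bound of Lemma~\ref{lem:adj} for the calls in Step 2, increased if necessary so that $\lambda\ge(3/\eps)\ln(6n/\beta)$.

\begin{prop}\label{prop:refine}
Algorithm~\ref{alg:refine} is $(\eps,\delta)$-DP. Suppose that $W$ is $\Lambda$-edge-connected, that $\cut_g(S)\le\cut_W(S)$ for all $S$, and that
\begin{equation}\label{eq:cond}
\Lambda\ge18p^2q\lambda/\zeta .
\end{equation}
Then, with probability at least $1-\beta$, every $S$ satisfies $|\cut_h(S)-\cut_g(S)|\le\zeta\,\cut_W(S)$.
\end{prop}
\begin{proof}
The maps $g\mapsto g^\pm/p^2$ have $\ell_1$-sensitivity at most $1$, and the vector $(\cut_g(C))_{C\in\TTT'}$ has $\ell_1$-sensitivity at most $p$. Privacy follows by composition, since Step 4 is post-processing.

With probability at least $1-\beta$, both calls in Step 2 succeed and every noise term in Step 3 has magnitude at most $p\lambda$. The assumptions on $W$ give $\Diag(\cut_g(C))\preceq\Gamma$ and $\Lambda I\preceq\Gamma$. By \eqref{eq:split} and \eqref{eq:cond},
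\[
\pm(\hat M-M(g))\preceq\alpha p\,\Gamma+3p^2\lambda I\preceq\frac{\zeta}{3q}\,\Gamma.
\]
Thus $g$ is feasible in Step 4 with $t=\zeta/(3q)$, and the output has $t\le2\zeta/(3q)$. It follows that $\pm(M(h)-M(g))\preceq(\zeta/q)\Gamma$.

Fix $S$, let $z$ be the labeling from Fact~\ref{fact:tree}, and set $x(C)=z(C)-z(\mathrm{parent}(C))\in\{0,\pm1\}$. Telescoping along the paths from $\{u\}$ and $\{v\}$ to the root gives $\langle a_e,x\rangle=1[u\in S]-1[v\in S]$. Hence $x^TM(f)x=\cut_f(S)$ for every weighted graph $f$. Also, $x^T\Gamma x\le q\cdot\cut_W(S)$ by the choice of $z$. Therefore,
\[
|\cut_h(S)-\cut_g(S)|\le(\zeta/q)\,x^T\Gamma x\le\zeta\,\cut_W(S).\qedhere
\]
\end{proof}

\subsection{Well-Connected Graphs}
Set $\Lambda=C_0\ell^{23}/(\gamma^3\eps)$ for a sufficiently large constant $C_0$. The \emph{classes} of a weighted graph are the equivalence classes of the relation ``no cut of weight less than $\Lambda$ separates $u$ from $v$''. They can be found by maximum flow computations. A graph has one class if and only if it is $\Lambda$-edge-connected.

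\begin{algorithm}[H]
\caption{Synthetic Graph}\label{alg:main}
\textbf{Input:} A weighted graph $G$.
\begin{enumerate}
\item For each pair $e$, set $g_0(e)=\max\{G(e)+\Lap(2/\eps)-2\Lambda,\,0\}$. Let $g(e)$ be $G(e)-g_0(e)$, clipped to $[0,3\Lambda]$.
\item Let $W_0$ have weight $3\Lambda$ on every pair, and set $L=\lceil2\log_2n\rceil$.
\item For $j=0,\dots,L$:
\begin{enumerate}
\item Let $h_j=\texttt{Refine}(g,W_j,\gamma/5)$, with parameters $\bigl(\frac{\eps}{2(L+1)},\frac{\delta}{L+1},\frac{\beta}{2(L+1)}\bigr)$.
\item Set $W'=h_j+W_j/4$, and let $Q$ contain one vertex from each class of $W'$.
\item Let $\Phi$ have weight $2\Lambda/|Q|$ on every pair inside $Q$, and set $W_{j+1}=W'+\Phi$.
\end{enumerate}
\item \textbf{Output} $H=g_0+h_L$.
\end{enumerate}
\end{algorithm}

\begin{theorem}[Private Cuts without Additive Error]\label{thm:connected}
Algorithm~\ref{alg:main} is efficient and $(\eps,\delta)$-DP. Let $G$ be a weighted graph with $c$ classes, and let $\kappa(S)=\min\{|S|,\,n-|S|,\,c-1\}$. With probability at least $1-\beta$, every $S\subseteq V$ satisfies
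\[
|\cut_H(S)-\cut_G(S)|\;\le\;\gamma\,\cut_G(S)+\gamma\Lambda\,\kappa(S).
\]
In particular, \eqref{eq:goal} holds if $G$ is $\Lambda$-edge-connected.
\end{theorem}
\begin{proof}
The release of $g_0$ is $(\eps/2,0)$-DP. Once $g_0$ is fixed, neighboring inputs give neighboring graphs $g$. Each $W_j$ is a function of earlier outputs, so privacy follows by composition.

By induction, all weights of $W_j$ lie in $[3\Lambda\cdot4^{-j},6\Lambda]$. Hence Fact~\ref{fact:tree} always applies, and the algorithm is efficient. In each call to \texttt{Refine} we have $\lambda=O(\ell^7p^2q^2/(\gamma^2\eps))$, where the hidden constant depends only polylogarithmically on $C_0$. As $p^4q^3=O(\ell^{16})$, condition \eqref{eq:cond} holds when $C_0$ is large enough.

With probability at least $1-\beta/2$, all noise terms in Step 1 have magnitude at most $\Lambda$. Assume that this is so. Then $\min\{G(e),\Lambda\}\le G(e)-g_0(e)\le3\Lambda$ for all $e$, and hence $G=g_0+g$. Moreover, every cut of weight at least $\Lambda$ in $G$ has weight at least $\Lambda$ in $g$.

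We show by induction that, as long as the calls to \texttt{Refine} succeed, $W_j$ is $\Lambda$-edge-connected and every $S$ satisfies
\begin{equation}\label{eq:inv}
\cut_g(S)\;\le\;\cut_{W_j}(S)\;\le\;2\,\cut_g(S)+4\Lambda\kappa(S)+2^{-j}\Lambda n^2.
\end{equation}
This holds for $j=0$. If it holds for $j$, then Proposition~\ref{prop:refine} applies, and since $\gamma/5\le1/4$ it gives
\[
\cut_g(S)\le\cut_{W'}(S)\le\cut_g(S)+\tfrac12\cut_{W_j}(S).
\]
By the left inequality, vertices in the same class of $G$ are in the same class of $W'$, so $|Q|\le c$. Writing $i=|S\cap Q|$, we have $\cut_\Phi(S)=2\Lambda i(|Q|-i)/|Q|$, and therefore
\[
\Lambda\min\{i,|Q|-i\}\le\cut_\Phi(S)\le2\Lambda\min\{i,|Q|-i\}\le2\Lambda\kappa(S).
\]
The last two displays imply \eqref{eq:inv} for $j+1$. A nontrivial cut that splits $Q$ has weight at least $\Lambda$ in $\Phi$. Any other nontrivial cut separates some vertex from the representative of its class, and so has weight at least $\Lambda$ in $W'$. Thus $W_{j+1}$ is $\Lambda$-edge-connected, which completes the induction.

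All calls succeed except with probability $\beta/2$. Fix a nontrivial $S$. We have $\Lambda\le\cut_g(S)+\Lambda\kappa(S)$, because $\cut_g(S)\ge\Lambda$ if $c=1$, and $\kappa(S)\ge1$ otherwise. Since $2^{-L}n^2\le1$, inequality \eqref{eq:inv} gives $\cut_{W_L}(S)\le3\,\cut_g(S)+5\Lambda\kappa(S)$. Finally,
\[
|\cut_H(S)-\cut_G(S)|=|\cut_{h_L}(S)-\cut_g(S)|\le\tfrac\gamma5\,\cut_{W_L}(S)\le\gamma\,\cut_G(S)+\gamma\Lambda\kappa(S).\qedhere
\]
\end{proof}

\subsection{When the Graph Is Not Well Connected}

\begin{theorem}[Private Sparsifier of the Strong Edges]\label{thm:all}
There are an integer $K=O(\ell^{24}/(\gamma^3\eps))$ and an efficient $(\eps,\delta)$-DP algorithm that, given any multigraph $G$, outputs a partition $\PPP$ and a weighted graph $H$ with the following properties. Let $B$ be the set of edges of $G$ that join different parts of $\PPP$. With probability at least $1-\beta$:
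\begin{enumerate}
\item $(1-\gamma)\,\cut_{G-B}(S)\le\cut_H(S)\le\cut_{G-B}(S)$ for every $S\subseteq V$.
\item Every edge of $B$ is $K$-weak. Consequently, $|B|\le K(b-1)$, where $b$ is the number of $K$-strong components, and $B$ lies in the first $2K\lceil\log_2n\rceil$ forests of every peeling of $G$.
\item $H$ has at most $b$ connected components.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $k$ be the value of $\Lambda$ for $n$ vertices, accuracy $\gamma/2$ and parameters $(\eps/2,\delta/2,\beta/(2n))$. Run Algorithm~\ref{alg:strong} with this $k$ and parameters $(\eps/2,\delta/2,\beta/2)$, to obtain $\PPP$ and the corresponding $K$. For each part $C$ with at least two vertices, run Algorithm~\ref{alg:main} on $G[C]$, with accuracy $\gamma/2$ and parameters $(\eps/2,\delta/2,\beta/(2n))$. Let $H$ be the union of the results, with all weights divided by $1+\gamma/2$.

Once $\PPP$ is fixed, an edge affects at most one of these runs, so the algorithm is $(\eps,\delta)$-DP. All runs succeed with probability at least $1-\beta$. In this case, every $G[C]$ is $k$-edge-connected by Theorem~\ref{thm:strong}. The threshold $\Lambda$ is increasing in the number of vertices, so Theorem~\ref{thm:connected} approximates $G[C]$ with no additive term. Item 1 follows from $\cut_{G-B}(S)=\sum_{C\in\PPP}\cut_{G[C]}(S\cap C)$ and $\frac{1-\gamma/2}{1+\gamma/2}\ge1-\gamma$. Item 2 follows from Theorem~\ref{thm:strong} and Proposition~\ref{prop:weak}. For Item 3, each part is connected in $H$ and is a union of $K$-strong components.
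\end{proof}

\subsection{Lower Bounds}
The first bound below concerns the connectivity threshold. The second holds on every individual graph. It shows that an algorithm that does not overestimate cuts must break the graph into about as many pieces as it has strong components.

\begin{theorem}[Weak Edges Are an Obstruction]\label{thm:lower}
Let $\mathcal A$ be $(\eps,\delta)$-DP on multigraphs, and let $k$ be a positive integer.
\begin{enumerate}
\item Suppose that on every $k$-edge-connected multigraph, $\mathcal A$ achieves \eqref{eq:goal} with $\gamma=1/2$ with probability at least $1/2$. Then $k\ge\frac1{3\eps}\ln\frac{1}{2/(n-1)+2\delta/\eps}$.
\item Suppose that on every multigraph, with probability at least $1-\beta$ the output of $\mathcal A$ overestimates no cut, and that $e^{4\eps k}(\beta+\delta/\eps)\le1/2$. Then on every multigraph with $b$ many $k$-strong components, the output has at least $b/4$ connected components in expectation.
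\end{enumerate}
\end{theorem}
\begin{proof}
By group privacy, multigraphs $G,G'$ at distance at most $r$ satisfy $\Pr_G[O]\le e^{r\eps}(\Pr_{G'}[O]+\delta/\eps)$ for every event $O$.

For Item 1, let $G_0$ be the path $1,\dots,n$ with $k$ copies of each edge. Let $G_i$ have $3k$ more copies of $\{i,i+1\}$, and let $O_i$ be the event that the output satisfies \eqref{eq:goal} for $G_i$. On $O_i$, the cut $\{1,\dots,i\}$ has output weight at least $2k$, and all other prefix cuts have output weight at most $3k/2$. So the events $O_1,\dots,O_{n-1}$ are disjoint, and one of them has probability at most $1/(n-1)$ under $G_0$. Hence $1/2\le e^{3\eps k}(1/(n-1)+\delta/\eps)$.

For Item 2, Proposition~\ref{prop:weak} shows that there are fewer than $kb$ weak edges. So at least $b/2$ strong components $C$ have $\cut_G(C)\le4k$. Fix one, and let $G'$ be $G$ without the edges leaving $C$. Under $G'$, the output has an edge leaving $C$ with probability at most $\beta$. Under $G$, this probability is therefore at most $1/2$. Whenever no edge leaves $C$, the set $C$ contains a connected component of the output.
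\end{proof}

The linear dependence on $c$ in Theorem~\ref{thm:connected} is also necessary. Take any graph on $c$ vertices, and attach $n-c$ new vertices to a fixed vertex by edges of weight $\lceil\Lambda\rceil$. The new graph has at most $c$ classes, and its cuts include those of the original graph. So, for constant $\eps$ and $\gamma$, the worst-case lower bound of \cite{DMN} gives additive error $\Omega(c)$.

\appendix
\section{A Private Approximation of the Adjacency Matrix}\label{app:adj}

This appendix proves Lemma~\ref{lem:adj}, using ingredients from earlier work. Regularizing a semidefinite program by a log-determinant, and releasing Gaussian samples from its solution, is due to Eli\'a\v{s}, Kapralov, Kulkarni and Lee \cite{EKKL}. We combine it with private multiplicative weights \cite{HR}, and with a diagonal certificate as in Grothendieck factorization \cite{Tropp}. The outer loop is again a peeling: it settles some of the pairs and continues with at most half of the weight, similarly to \cite{PREM}. The algorithms of \cite{FLPXZ,EKK} pursue a related goal. We include a full proof because we need an error that scales with the test vector.

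Let $0<\theta\le1/8$. For a symmetric matrix $\Delta$ with zero diagonal, define
\[
X(\Delta)=\arg\max\bigl\{\theta\langle\Delta,X\rangle+\ln\det X\;:\;X\succ0,\ X_{vv}=1\text{ for all }v\bigr\}.
\]
The maximizer exists and is unique, and its entries lie in $[-1,1]$.

\begin{lem}\label{lem:logdet}
Let $X=X(\Delta)$.
\begin{enumerate}
\item We have $(\Delta X)_{vv}\ge0$ for all $v$, and $\Delta\preceq\theta^{-1}I+\Diag((\Delta X)_{vv})$.
\item Let $X'=X(\Delta')$, where $\sum_{u,v}|\Delta_{uv}-\Delta'_{uv}|\le2$. For every $\delta_0\in(0,1)$, the distributions $\NNN(0,X)$ and $\NNN(0,X')$ are $(8\theta(1+\ln(1/\delta_0)),\delta_0)$-indistinguishable.
\item If $\tilde X$ is feasible and its objective value is within $\xi^2$ of the maximum, then $\NNN(0,\tilde X)$ and $\NNN(0,X)$ are within total variation distance $\xi$.
\end{enumerate}
\end{lem}
\begin{proof}
Optimality gives $X^{-1}=\Diag(y)-\theta\Delta$ for some vector $y$. The diagonal of $X^{-1}X=I$ shows that $y_v=1+\theta(\Delta X)_{vv}$. Also, $y_v=(X^{-1})_{vv}\ge1/X_{vv}=1$. Together with $X^{-1}\succ0$, this proves Item 1.

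For Item 2, let $\nu_i$ be the eigenvalues of $X^{-1/2}X'X^{-1/2}$, and let $\rho^2=\sum_i(\nu_i-1)^2$. The vectors $X^{1/2}e_v$ have unit length, so $|X'_{uv}-X_{uv}|\le\rho$ for all $u,v$. Since $X-X'$ has zero diagonal, the two optimality conditions give
\[
\frac{\rho^2}{1+\rho}\le\sum_i\frac{(\nu_i-1)^2}{\nu_i}=\langle X'^{-1}-X^{-1},X-X'\rangle=\theta\langle\Delta'-\Delta,X'-X\rangle\le2\theta\rho.
\]
Hence $\rho\le4\theta$. By the same argument with $X$ and $X'$ exchanged, the numbers $b_i=1/\nu_i-1$ satisfy $\|b\|_2\le4\theta\le1/2$.

For a sample from $\NNN(0,X)$, the logarithm of the ratio of the two densities is distributed as
\[
\tfrac12\sum_ib_i(w_i^2-1)+\tfrac12\sum_i\bigl(b_i-\ln(1+b_i)\bigr),
\]
where the $w_i$ are independent standard Gaussians. The second term is at most $\|b\|_2^2/2\le\theta$. For the first, use $\mathbb E\,e^{x(w_i^2-1)}\le e^{2x^2}$ for $|x|\le1/4$, with $x=b_i/(16\theta)$. By Markov's inequality, the first term is at most $8\theta(1/8+\ln(1/\delta_0))$ except with probability $\delta_0$. The other direction is symmetric, so Item 2 follows.

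For Item 3, the optimality condition shows that the gap in objective values equals $\tr(X^{-1}\tilde X)-n-\ln\det(X^{-1}\tilde X)$. This is twice the Kullback--Leibler divergence between the two Gaussians, and Pinsker's inequality applies.
\end{proof}

The algorithm uses the following parameters, where $C_1$ is a large constant:
\begin{gather*}
R=\lceil\log_2(2+\eps m)\rceil,\qquad\eta=\frac{\alpha}{32R},\qquad T=\Bigl\lceil\frac{2\ln n}{\eta^2}\Bigr\rceil,\qquad J=\Bigl\lceil\frac{C_1}{\eta^2}\ln\frac{nRT}{\beta}\Bigr\rceil,\qquad N=R(2TJ+1),\\
\eps_0=\frac{\eps}{4\sqrt{N\ln(4/\delta)}},\qquad\delta_0=\frac{\delta}{4N},\qquad\theta=\frac{\eps_0}{8(1+\ln(1/\delta_0))},\qquad\tau=\frac3{\eps_0}\ln\frac{4nR}{\beta}.
\end{gather*}

\begin{algorithm}[H]
\caption{Private Adjacency Matrix}\label{alg:adj}
\textbf{Input:} A weighted graph $g$, and public parameters $m$ and $\alpha$.
\begin{enumerate}
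\item Let $E$ be the set of all pairs, and set $h=0$.
\item For $r=0,\dots,R-1$, let $m_r=2^{-r}m$, let $f$ equal $g$ on $E$ and $0$ elsewhere, and do:
\begin{enumerate}
\item For $i=1,\dots,T$:
\begin{enumerate}
\item For $e\in E$, set $\omega_i(e)=\exp(\eta\sum_{j<i}Y_j(e))$ and $f_i(e)=m_r\,\omega_i(e)/(1+\sum_{e'\in E}\omega_i(e'))$. Set $f_i=0$ outside $E$, and $\Delta_i=A_f-A_{f_i}$.
\item Draw $J$ samples from each of $\NNN(0,X(\Delta_i))$ and $\NNN(0,X(-\Delta_i))$. Let $Y_i$ be half the difference between the two empirical second-moment matrices, with entries clipped to $[-1,1]$.
\end{enumerate}
\item Let $\bar f=\frac1T\sum_if_i$, and let $d$ and $\bar d$ be the degree vectors of $f$ and $\bar f$. Set
\[
t(v)=\tfrac1T\textstyle\sum_i(\Delta_iY_i)_{vv}+\eta\,(d(v)+\bar d(v)).
\]
\item Let $U=\{v:\ t(v)-16\eta\,d(v)+\Lap(3/\eps_0)>\tau\}$.
\item For each $e\in E$ that is disjoint from $U$, set $h(e)=\bar f(e)$ and remove $e$ from $E$.
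\end{enumerate}
\item \textbf{Output} $h$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:adj}]
We solve the concave programs accurately enough that, by Item 3 of Lemma~\ref{lem:logdet}, the whole run is within total variation distance $\min(\beta,\delta)/8$ of a run with exact solutions. This takes polynomial time. It remains to show that the exact run is $(\eps,\delta/2)$-DP and fails with probability at most $\beta/2$.

\paragraph{Privacy.} The set $E$ and the graphs $f_i$ are functions of the earlier samples and the earlier sets $U$. Given these, each Gaussian sample is $(\eps_0,\delta_0)$-DP by Item 2 of Lemma~\ref{lem:logdet}. The vector $t-16\eta d$ has $\ell_1$-sensitivity at most $2+30\eta\le3$, so each set $U$ is $(\eps_0,0)$-DP. There are $N$ releases in total, and advanced composition \cite{DRV} gives $(\eps,\delta/2)$-DP.

\paragraph{Accuracy.} Let $Z_i=\frac12(X(\Delta_i)-X(-\Delta_i))$. A product of two Gaussians of unit variance is subexponential. So, by Bernstein's inequality and a union bound, with probability at least $1-\beta/4$ every entry of every $Y_i$ is within $\eta$ of the corresponding entry of $Z_i$. With probability at least $1-\beta/4$, all Laplace terms have magnitude at most $\tau$. Assume both events.

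Consider a round $r$ with $\|f\|_1\le m_r$, which holds for $r=0$. Let $\phi(v)=\frac1T\sum_i(\Delta_iZ_i)_{vv}$. Apply Item 1 of Lemma~\ref{lem:logdet} to $\Delta_i$ and to $-\Delta_i$, and average over $i$. This gives $\phi\ge0$ and
\begin{equation}\label{eq:cert}
\pm(A_f-A_{\bar f})\preceq\theta^{-1}I+2\Diag(\phi).
\end{equation}
Replacing $Z_i$ by $Y_i$ changes $\phi(v)$ by at most $\eta(d(v)+\bar d(v))$. Hence $0\le\phi(v)\le t(v)$.

The vectors $f_i/m_r$ are the multiplicative weights distributions on $E$ together with one extra element of gain $0$. There are at most $n^2$ elements, and the gains lie in $[-1,1]$. The standard regret bound \cite{AHK}, against the distribution defined by $f/m_r$, gives
\[
\frac1T\sum_i\sum_{e\in E}(f(e)-f_i(e))\,Y_i(e)\le m_r\Bigl(\eta+\frac{2\ln n}{\eta T}\Bigr)\le2\eta m_r.
\]
The left side equals $\frac12\sum_v\frac1T\sum_i(\Delta_iY_i)_{vv}$. Since $\sum_v(d(v)+\bar d(v))\le4m_r$, we get $\sum_vt(v)\le8\eta m_r$.

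Every $v\in U$ has $t(v)>16\eta\,d(v)$, and $t$ is nonnegative. Therefore $\sum_{v\in U}d(v)\le m_r/2$. The pairs that remain in $E$ all meet $U$, so their weight is at most $m_{r+1}$. This maintains the assumption for the next round.

Every $v\notin U$ has $\phi(v)\le t(v)\le16\eta\,d(v)+2\tau$. Let $\Delta^{(r)}$ be the part of $A_g-A_h$ supported on the pairs removed in round $r$. It is the principal submatrix of $A_f-A_{\bar f}$ on $V\setminus U$, padded with zeros. So \eqref{eq:cert} gives
\[
\pm\Delta^{(r)}\preceq32\eta\,D_g+(\theta^{-1}+4\tau)I.
\]
The pairs that are never removed have total weight at most $2^{-R}m\le1/\eps$. Their adjacency matrix therefore has norm at most $1/\eps$. Summing over the rounds,
\[
\pm(A_g-A_h)\preceq\alpha D_g+\bigl(R(\theta^{-1}+4\tau)+1/\eps\bigr)I.
\]
Finally, write $\ell'=\ln\frac{n(2+\eps m)}{\alpha\delta\beta}$. Then $R=O(\ell')$ and $N=O(\ell'^7/\alpha^4)$, so both $\theta^{-1}$ and $\tau$ are $O(\ell'^5/(\alpha^2\eps))$. This gives the stated value of $\lambda$.
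\end{proof}

\end{document}
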